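# Zeros and approximation of quantum partition functions up to the hardness threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the partition function $\operatorname{tr}e^H$, where $H$ is a linear combination of Pauli strings, each string acts on at most $k$ qubits and each qubit belongs to at most $\Delta$ strings. We prove that $\operatorname{tr}e^H\ne0$ if all coefficients are at most $1/(\Delta+3\sqrt{k\Delta})$ in absolute value, and that below this bound a classical algorithm approximates $\operatorname{tr}e^H$ in polynomial time. We also prove that approximation is NP-hard once the coefficients exceed an absolute constant times this bound. This determines the order of the computational threshold for all $k$ and $\Delta$. For $k=o(\Delta)$ the threshold is $(1+o(1))/\Delta$, the same as for the classical Ising model. For quantum pair interactions in an arbitrary external field, we establish a zero-free region and an algorithm within a factor of $2$ of the optimal bound on the total interaction of a site.

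## 1. Introduction and main results

The partition function of a quantum spin system is $\operatorname{tr}e^H$, where we absorb the sign and the inverse temperature into $H$. For diagonal $H$ it is a sum $\sum_xe^{f(x)}$ over the Boolean cube.

A. Barvinok and N. Barvinok [BB21] studied real quadratic and cubic polynomials $f$. They showed that this sum has no zeros nearby, and can be approximated in quasi-polynomial time, as long as the total interaction of every variable stays below $1$. They showed that $1$ cannot be increased, and asked about higher degrees. Their proof conditions on the values of spins, which is not possible when the interactions do not commute. For such interactions, the known algorithms and the known hardness results are separated by a wide range of temperatures. In this paper we locate the transition.

A *Pauli string* on $n$ qubits is a tensor product of $n$ matrices from $\{I,\sigma^x,\sigma^y,\sigma^z\}$. Its *support* is the set of qubits where the factor is not $I$. Any two strings commute or anticommute. We consider
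$$H=\sum_{P\in\mathcal E}a_PP,\qquad a_P\in\mathbb C,$$
where $\mathcal E$ is a set of strings other than the identity, each with support of size at most $k$. Our main result is the following.

**(1.1) Theorem.** *Suppose that $0<\alpha\le s$, that $|a_P|\le\alpha$ for all $P$, and that*
$$\sum_{P:\ i\in\operatorname{supp}P}|a_P|\le s\quad\text{for}\quad i=1,\dots,n.$$
*If $s+3\sqrt{k\alpha s}\le1$, then $\operatorname{tr}e^H\ne0$.*

We say that $H$ has *degree* at most $\Delta$ if every qubit lies in the supports of at most $\Delta$ strings from $\mathcal E$. Then Theorem 1.1 applies whenever
$$|a_P|\le\frac1{\Delta+3\sqrt{k\Delta}}\quad\text{for all}\quad P\in\mathcal E.$$
To approximate a non-zero number *within relative error $\epsilon$* means to find a value of its logarithm within additive error $\epsilon$.

**(1.2) Theorem.** *Fix $0<\delta<1$, and suppose that in Theorem 1.1 we have $s+3\sqrt{k\alpha s}\le1-\delta$. Then $\operatorname{tr}e^H$ can be approximated within relative error $0<\epsilon<1$*

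1. *deterministically, in time $(n+|\mathcal E|)^{O(\ln(2n/\epsilon))}$;*
2. *deterministically, in time $(n/\epsilon)^{O(1)}$, if $k$ and the degree are fixed;*
3. *with probability at least $3/4$, by a classical randomized algorithm whose expected number of operations with real numbers is polynomial in $n$, $|\mathcal E|$, $1/\delta$ and $1/\epsilon$, with no restriction on $k$ or the degree.*

### (1.3) The constant 1 is optimal

Let $H=-\beta\sum\sigma_i^z\sigma_j^z$, the sum being over the edges of a $\Delta$-regular graph with $\Delta\ge3$. If
$$\beta>\frac12\ln\frac{\Delta}{\Delta-2},$$
then $\operatorname{tr}e^H$ has no fully polynomial randomized approximation scheme unless NP = RP [SS14], [G+16]. As $\Delta$ grows and $\beta$ stays close to this bound, $s\to1$ and $k\alpha s\to0$. So the number $1$ in Theorem 1.2 cannot be increased.

The term $\sqrt{k\alpha s}$ is needed as well, for a reason that has no classical counterpart. Take $k+1$ strings, and for each pair of them take a qubit on which one acts as $\sigma^x$ and the other as $\sigma^z$. The degree is $2$ and the strings pairwise anticommute. If all $a_P=\beta$, then $\operatorname{tr}e^H$ is proportional to $\cosh(\beta\sqrt{k+1})$, which has a zero of absolute value $\pi/(2\sqrt{k+1})$. We show that this effect also causes computational hardness.

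**(1.4) Theorem.** *There are absolute constants $k_0$ and $C$ with the following property. For all $k\ge k_0$ and $\Delta\ge2$ there is a rational $0<\beta\le C/\sqrt{k\Delta}$ such that it is NP-hard to approximate $\operatorname{tr}e^H$ within a factor of $2$, for $H$ of degree at most $\Delta$, with supports of size at most $k$ and with all $a_P=\beta$.*

Let $\beta^*(k,\Delta)$ be the supremum of those $\beta$ for which $\operatorname{tr}e^H$ has a fully polynomial approximation scheme on all $H$ of degree at most $\Delta$, with supports of size at most $k$ and real coefficients $|a_P|\le\beta$. It makes no difference below whether the scheme is deterministic or randomized.

**(1.5) Corollary.** *Suppose that NP $\ne$ RP. Then for some absolute constant $C'$ and all $k\ge2$, $\Delta\ge3$,*
$$\frac1{\Delta+3\sqrt{k\Delta}}\ \le\ \beta^*(k,\Delta)\ \le\ \min\left\{\frac12\ln\frac\Delta{\Delta-2},\ \frac{C'}{\sqrt{k\Delta}}\right\}.$$
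*Hence $\beta^*$ is of order $1/(\Delta+\sqrt{k\Delta})$, and $\beta^*=(1+o(1))/\Delta$ when $k=o(\Delta)$.*

This follows from Theorem 1.2, Section 1.3 and Theorem 1.4. For $k<k_0$, the second upper bound follows from the first, which is at most $3/\Delta$.

In Theorem 1.1, terms acting on one qubit count towards $s$. For pair interactions we can allow an arbitrary external field, as in [BB21]. Here site $i$ carries any finite-dimensional Hilbert space, subscripts indicate the sites on which an operator acts, and $\|\cdot\|$ is the operator norm.

**(1.6) Theorem.** *Let $0<\delta<1$ and let*
$$H=\sum_ib_i+\sum_{i<j}h_{ij},\qquad W=\sum_iw_i+\sum_{i<j}w_{ij},$$
*where the $b_i$ and $h_{ij}$ are Hermitian and, for all $i$,*
$$\sum_{j:\ j\ne i}\|h_{ij}\|\le\frac{1-\delta}2,\qquad\|w_i\|+\sum_{j:\ j\ne i}\|w_{ij}\|\le1.$$
*Then $\operatorname{tr}e^{H+zW}\ne0$ for all complex $z$ with $|z|<\delta^2/120$.*

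*If $\delta$ and a bound on the dimensions of the sites are fixed, then $\operatorname{tr}e^H$ can be approximated deterministically within relative error $\epsilon$ in time $n^{O(\ln(2n/\epsilon))}$. If the degree of the interaction graph is fixed too, the time is $(n/\epsilon)^{O(1)}$.*

Running times of deterministic algorithms are stated up to a factor polynomial in the bit size of the input. By Section 1.3, the constant $1/2$ cannot be replaced by a number greater than $1$ in the algorithmic statement, unless NP-hard problems have randomized quasi-polynomial algorithms.

### (1.7) Earlier work

Harrow, Mehraban and Soleimanifar [H+20] brought the interpolation method of [Ba16] to quantum systems. For pair interactions of norm at most $\beta$, Mann and Helmuth [MH21] obtained a polynomial-time algorithm when $\beta\le1/(e^4\Delta)$. Theorem 1.6 reaches every $\beta<1/(2\Delta)$, in any field.

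For larger supports, the bounds of [MM24], [B+24] and [Ki26] are at best of order $1/(k\Delta)$ in the worst case. The strongest bound known to us is that of Putterman, Zlokapa and Cotler [P+26], who treat $s$ of order $1/\sqrt k$, that is, coefficients of order $1/(\Delta\sqrt k)$. The special case $\alpha=s$ of Theorem 1.1 is of that order, and we claim no novelty for it.

For the classical Ising model, Patel, Regts and Stam [P+24] found an asymptotically optimal zero-free disc. Yin and Zhang [YZ26] gave a deterministic polynomial-time algorithm at zero field with no bound on the degree. Classical interactions of many spins are studied in [Ba17] and [Ba26].

Several ingredients of our proofs are known.

- The linear equations of Section 2 are of Kirkwood–Salsburg type, see [Ru69].
- Deriving bounds from a symmetry applied at one site goes back at least to [AS80].
- Exchanging two copies of a quantum system in order to bound correlations is used in [K+14].
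- The maximum of $\sum_v\langle P_v\rangle^2$, which appears in Section 5, is the graph parameter studied in [X+24].

### (1.8) What is new, and what remains open

The new results are the sharp constant for non-commuting interactions, the joint dependence on $k$ and $\Delta$, the matching hardness, and the constant $1/2$ in an arbitrary field. In Sections 2 and 3 we never expand an exponential beyond the first order. We keep the remainder in integral form, as the partition function of a modified system. This avoids the constant factors lost in cluster expansions.

We do not know whether Theorem 1.6 holds with $1$ in place of $1/2$. So neither of our zero-freeness theorems contains the theorems of [BB21]. We do not determine the leading constant of $\beta^*$ when $k$ is comparable with $\Delta$ or larger. Without a bound on the degree, our deterministic algorithms are only quasi-polynomial.

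## 2. Proof of Theorem 1.1

### (2.1) Definitions and notation

Let $\tau=2^{-n}\operatorname{tr}$. A *profile* $\lambda$ assigns to each $P\in\mathcal E$ a step function $\lambda_P:[0,1]\to[-1,1]$. For $t'\le t$, we define $U_\lambda(t,t')$ by
$$\frac{\partial}{\partial t}U_\lambda(t,t')=\Big(\sum_P\lambda_P(t)a_PP\Big)U_\lambda(t,t'),\qquad U_\lambda(t',t')=I.$$
A *state* is a pair $\pi=(\lambda,S)$, where $S$ is any Pauli string, possibly $I$. We put
$$T(\lambda,S)=\tau\big(S\,U_\lambda(1,0)\big),\qquad M(\lambda)=\sum_P|a_P|\int_0^1\big(1-\lambda_P(t)\big)\,dt.$$
For the constant profiles we have $T(\mathbf 1,I)=\tau(e^H)$ and $T(\mathbf 0,I)=1$. Also, $|T|\le\exp\sum_P|a_P|$ on all states.

For strings $S$ and $R$, let $S*R$ be the string proportional to $SR$. It equals $I$ only if $R=S$.

For $R\in\mathcal E$ and $t\in[0,1]$, we define a profile $\lambda^{R,t}$ as follows. For every $P$ that anticommutes with $R$, change the sign of $\lambda_P$ on the shorter of the intervals $[0,t]$ and $[t,1]$.

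Finally, let
$$u=\sqrt{k\alpha s},\qquad\eta=\frac u{ks},\qquad q=se^u+ue^{2u}.$$
Note that $\alpha/\eta=u$ and $\eta\le1$. Suppose that $s+3u\le1-\delta$ for some $\delta\ge0$. Then $u\le1/3$, so $e^u\le1.4$, and
$$q\le e^u(1-\delta-1.6u)\le(1-\delta)e^{-0.6u}<1-\delta.\tag{2.1.1}$$
We define the *weight* of a state by
$$\omega(\lambda,S)=e^{\eta M(\lambda)}\quad\text{if }S\ne I,\qquad\omega(\lambda,I)=\eta^{-1}e^{\eta M(\lambda)+u}.$$
Thus $\omega\ge1$.

**(2.2) Lemma.** *Let $\lambda^\theta$, $0\le\theta\le1$, be profiles that depend on $\theta$ affinely. Then*
$$T(\lambda^1,S)-T(\lambda^0,S)=\sum_{R\in\mathcal E}a_R\int_0^1\!\!\int_0^1\zeta\,\big(\lambda^1_R(t)-\lambda^0_R(t)\big)\,T\big((\lambda^\theta)^{R,t},S*R\big)\,dt\,d\theta,$$
*where $\zeta=\zeta(S,R,t)\in\{\pm1,\pm\sqrt{-1}\}$ is explicit.*

*Proof.* By Duhamel's formula,
$$\frac d{d\theta}T(\lambda^\theta,S)=\sum_Ra_R\int_0^1\big(\lambda^1_R(t)-\lambda^0_R(t)\big)\,\tau\big(S\,U_{\lambda^\theta}(1,t)\,R\,U_{\lambda^\theta}(t,0)\big)\,dt.$$
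If $t\ge1/2$, move $R$ to the left through $U_{\lambda^\theta}(1,t)$. If $t<1/2$, move $R$ to the right through $U_{\lambda^\theta}(t,0)$ and use the cyclicity of the trace. In both cases, the strings that anticommute with $R$ change sign on the interval that is crossed. The factor in front becomes $SR$ or $RS$, which equals $\zeta\,(S*R)$. It remains to integrate over $\theta$. ∎

We call a triple $\mu=(R,t,\theta)\in\mathcal E\times[0,1]^2$ a *move*. We write $\int d\mu$ for the sum over $R$ and the integral over $t$ and $\theta$.

**(2.3) Lemma.** *To each state $\pi=(\lambda,S)$ and each move $\mu$ one can assign a state $\pi^\mu$ and a number $c_\pi(\mu)$ so that the following holds.*

1. *If $S\ne I$, then*
$$T(\pi)=\int c_\pi(\mu)T(\pi^\mu)\,d\mu\qquad\text{and}\qquad\int|c_\pi(\mu)|\,\omega(\pi^\mu)\,d\mu\le q\,\omega(\pi).$$
2. *If $S=I$, then the string of $\pi^\mu$ is never $I$, and*
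$$T(\pi)=\tau(e^H)+\int c_\pi(\mu)T(\pi^\mu)\,d\mu\qquad\text{and}\qquad\int|c_\pi(\mu)|\,\omega(\pi^\mu)\,d\mu\le\omega(\pi).$$

*Proof.* Write $M=M(\lambda)$.

Suppose that $S\ne I$. Choose a qubit $i\in\operatorname{supp}S$ and a string $Q$ with support $\{i\}$ that anticommutes with $S$. Let $\mathcal E_Q$ be the set of strings in $\mathcal E$ that anticommute with $Q$. They all act on $i$, so $\sum_{R\in\mathcal E_Q}|a_R|\le s$.

Define $\lambda^\theta_P=\theta\lambda_P$ for $P\in\mathcal E_Q$, and $\lambda_P^\theta=\lambda_P$ otherwise. Then $Q$ commutes with $U_{\lambda^0}(1,0)$. Conjugating by $Q$ gives $T(\lambda^0,S)=-T(\lambda^0,S)$, so $T(\lambda^0,S)=0$. Lemma 2.2 now gives the identity of Part 1, with
$$\pi^\mu=(\lambda',S*R),\qquad\lambda'=(\lambda^\theta)^{R,t}.$$
Here $c_\pi(\mu)=\zeta a_R\lambda_R(t)$ for $R\in\mathcal E_Q$, and $c_\pi(\mu)=0$ otherwise.

Let $R\in\mathcal E_Q$. Since $i\in\operatorname{supp}R$, the function $\lambda'_P$ differs from $\lambda_P$ only if the support of $P$ meets that of $R$. The sum of $|a_P|$ over these $P$ is at most $ks$. Each such $\lambda_P$ is multiplied by some $\theta'\in[0,1]$, and has its sign changed on an interval of length $0\le l\le1/2$. Hence
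$$\int_0^1|\lambda'_P(t')-\lambda_P(t')|\,dt'\le l(1+\theta')+(1-l)(1-\theta')\le1.$$
It follows that $M(\lambda')\le M+ks$, and so
$$\frac{|c_\pi(\mu)|\,\omega(\pi^\mu)}{\omega(\pi)}\le\begin{cases}|a_R|e^u&\text{if }R\in\mathcal E_Q,\ R\ne S,\\ \alpha\eta^{-1}e^{2u}=ue^{2u}&\text{if }R=S.\end{cases}\tag{2.3.1}$$
Integrating over the moves, we obtain at most $q$.

Suppose now that $S=I$. Apply Lemma 2.2 to $\lambda^\theta=\mathbf 1+\theta(\lambda-\mathbf 1)$. We get the identity of Part 2, with
$$\pi^\mu=\big((\lambda^\theta)^{R,t},R\big),\qquad c_\pi(\mu)=\zeta a_R\big(\lambda_R(t)-1\big).$$
We have $M(\lambda^\theta)=\theta M$. As above, the change of signs adds at most $ks$ to it. Hence
$$\frac{|c_\pi(\mu)|\,\omega(\pi^\mu)}{\omega(\pi)}\le|a_R|\big(1-\lambda_R(t)\big)\,\eta\,e^{-\eta(1-\theta)M}.\tag{2.3.2}$$
The integral of the right-hand side over the moves is
$$\eta M\int_0^1e^{-\eta(1-\theta)M}\,d\theta=1-e^{-\eta M}\le1.\qquad∎$$

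### (2.4) Proof of Theorem 1.1

Suppose that $\tau(e^H)=0$. Let $K$ be the supremum of $|T(\pi)|/\omega(\pi)$ over the states with $S\ne I$. It is finite, since $T$ is bounded and $\omega\ge1$.

By Part 2 of Lemma 2.3, the inequality $|T|\le K\omega$ holds on the states with $S=I$ as well. Then Part 1 gives $K\le qK$, and by (2.1.1) we get $K=0$. So $T$ vanishes on all states, which contradicts $T(\mathbf 0,I)=1$. ∎

If the strings of $\mathcal E$ commute, no signs are ever changed and a move adds at most $s$ to $M$. The proof then works with $k$ replaced by $1$. So the dependence on $k$ comes entirely from non-commutativity.

## 3. Proof of Theorem 1.6

In this section we prove that there are no zeros. The algorithm is in Section 4.

### (3.1) Definitions and notation

We may assume that all $w_i=0$. Indeed, we can attach to site $i$ a new site of dimension $1$ and regard $w_i$ as a pair term.

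A *system* is a pair $(H,W)$, on any finite number of sites, that satisfies the hypotheses of the theorem with our fixed $\delta$ and has all $w_i=0$.

An *insertion* $O$ of length $r$ consists of times $0\le t_1\le\dots\le t_r\le1$ and operators $A_1,\dots,A_r$, each of norm at most $1$ and acting on at most two sites. For an operator $G$, let
$$T(G;O)=\operatorname{tr}\big(e^{(1-t_r)G}A_r\,e^{(t_r-t_{r-1})G}\cdots A_1\,e^{t_1G}\big).$$
We write $T(G;O,A(t))$ when a further operator $A$ is placed at time $t$, and extend this notation linearly in $A$. Near $z=0$ we consider the function
$$f(z)=\frac{T(H+zW;O)}{\operatorname{tr}e^{H+zW}}.\tag{3.1.1}$$
By Hölder's inequality for Schatten norms, $|f(0)|\le1$.

For power series, $f\ll F$ means that each coefficient of $f$ is at most the corresponding coefficient of $F$ in absolute value. Let
$$\Theta(z,y)=(1-\delta+2z)\exp\big\{y+(1+2z)e^y-1\big\},$$
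and let $\varphi(z)$ be the solution of
$$\varphi'=\frac{4e^\varphi}{1-\Theta(z,\varphi)},\qquad\varphi(0)=0.\tag{3.1.2}$$
The Taylor coefficients of $\Theta$ are non-negative and $\Theta(0,0)<1$. Hence the coefficients of $\varphi$ are non-negative too.

For $|z|\le\delta/20$ and $|y|\le\delta/10$ we have
$$|\Theta(z,y)|\le(1-0.9\delta)e^{0.33\delta}\le1-0.4\delta.$$
So the right-hand side of (3.1.2) is bounded there by $12/\delta$. By the Cauchy–Picard theorem, $\varphi$ is holomorphic for $|z|<\delta^2/120$.

### (3.2) Two copies of a system

Take a second copy $i'$ of each site $i$, and let $F_i$ be the unitary operator that exchanges $i$ and $i'$. We call an operator *even at $i$* if it commutes with $F_i$, and *odd at $i$* if it anticommutes with $F_i$.

Let $g_{ij}=h_{ij}+zw_{ij}$. We write $g_{i'j}$ and so on for the same operator acting on the indicated copies. Put
$$g^\pm_{ij}=\tfrac12\big(g_{ij}+g_{i'j'}\big)\pm\tfrac12\big(g_{ij'}+g_{i'j}\big).$$
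Then $g^+_{ij}$ is even at every site, while $g^-_{ij}$ is odd at $i$ and $j$ and even elsewhere. For numbers $0\le\lambda_{ij}\le1$, let
$$G_\lambda=\sum_i(b_i+b_{i'})+\sum_{i<j}\big(g_{ij}^++\lambda_{ij}g_{ij}^-\big)=H_\lambda+zW_\lambda.$$
So $G_{\mathbf 1}$ describes two independent copies of $H+zW$. We need two properties.

First, $(H_\lambda,W_\lambda)$ is again a system, on twice as many sites. Indeed, site $i$ interacts with $j$ and $j'$ with the coefficients $(1+\lambda_{ij})/2$ and $(1-\lambda_{ij})/2$, which add up to $1$.

Second, if $\lambda_{ij}=\theta_i\theta_j$ with $0\le\theta_i\le1$, then
$$\operatorname{tr}e^{H_\lambda}\le\operatorname{tr}e^{H_{\mathbf 1}}.\tag{3.2.1}$$
To see this, conjugate $H_{\mathbf 1}$ by each $F_i$ independently with probability $(1-\theta_i)/2$. The expectation of the result is $H_\lambda$, and $A\mapsto\operatorname{tr}e^A$ is convex on Hermitian operators.

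**(3.3) Lemma.** *For every system and every insertion of length $r$, the function (3.1.1) satisfies $f\ll e^{r\varphi}$.*

*Proof.* We show by induction on $m$, for all systems and insertions at once, that the inequality holds for the coefficients of $z^0,\dots,z^m$. The case $m=0$ is Hölder's inequality. Assume it for $m$. Below, $\ll$ refers to the coefficients up to $z^m$, and it suffices to prove that $f'\ll(e^{r\varphi})'$.

*Step 1: the derivative.* Let $O$ act on the first copy. By Duhamel's formula and the quotient rule,
$$f'(z)=\frac1{\operatorname{tr}e^{G_{\mathbf 1}}}\sum_{i<j}\int_0^1T\big(G_{\mathbf 1};O,(w_{ij}-w_{i'j'})(t)\big)\,dt.$$
We have $w_{ij}-w_{i'j'}=D_{ij}+D_{ji}$, where
$$D_{ij}=\tfrac12\big(w_{ij}-w_{i'j}+w_{ij'}-w_{i'j'}\big),\qquad D_{ji}=\tfrac12\big(w_{ij}+w_{i'j}-w_{ij'}-w_{i'j'}\big).$$
The operator $D_{vj}$ is odd at $v$ and even at all other sites.

*Step 2: a walk to the insertion.* Let $\Lambda$ be the set of sites on which the operators of $O$ act, so $|\Lambda|\le2r$. Consider a trace $T(G_\lambda;\dots)$ in which we insert $O$ and, at some times, the operators
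$$D_{v_0j},\quad g^-_{v_0v_1},\quad\dots,\quad g^-_{v_{\ell-1}v_\ell}.$$
Suppose that $v=v_\ell\notin\Lambda$. Every inserted operator is even or odd at $v$, and the number of odd ones is odd. Hence the trace vanishes if $\lambda_{vi}=0$ for all $i$, as conjugation by $F_v$ shows.

Let $\lambda^\theta$ be obtained from $\lambda$ by multiplying all $\lambda_{vi}$ by $\theta$. By Duhamel's formula,
$$T(G_\lambda;\dots)=\sum_i\lambda_{vi}\int_0^1\!\!\int_0^1T\big(G_{\lambda^\theta};\dots,g^-_{vi}(t)\big)\,dt\,d\theta.$$
This extends the walk $v_0,\dots,v_\ell$ by one step. We start with $\ell=0$ and $\lambda=\mathbf 1$, and repeat until the walk reaches $\Lambda$. Throughout, $\lambda$ has the product form required in (3.2.1).

Each $g^-_{vi}$ is a linear combination of two-site operators of norm at most $1$. The sum of the majorants of its coefficients is at most $2\|h_{vi}\|+2z\|w_{vi}\|$, and
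$$\sum_i\big(2\|h_{vi}\|+2z\|w_{vi}\|\big)\ll1-\delta+2z.$$
So the walks that have not stopped after $\ell$ steps contribute $O\big((1-\delta+2|z|)^\ell\big)$, with a constant that may depend on the system. The expansion therefore converges uniformly near $z=0$, and we may compare Taylor coefficients term by term.

We have expressed $f'$ as a sum, over $\ell\ge0$ and over walks ending in $\Lambda$, of averages of the functions
$$\frac{T(G_\lambda;O^*)}{\operatorname{tr}e^{G_{\mathbf 1}}}\tag{3.3.1}$$
multiplied by polynomial coefficients. Here $O^*$ is an insertion of length $r+1+\ell$. Sum over the walks backwards from $v_\ell\in\Lambda$, and note that the operators $D_{v_0j}$ contribute $\sum_j2\|w_{v_0j}\|\le2$. We find that for a given $\ell$ the majorants of the coefficients add up to at most
$$4r(1-\delta+2z)^\ell.\tag{3.3.2}$$

*Step 3: a single term.* The function (3.3.1) equals $f^*(z)R(z)$, where
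$$f^*=\frac{T(G_\lambda;O^*)}{\operatorname{tr}e^{G_\lambda}},\qquad R=\frac{\operatorname{tr}e^{G_\lambda}}{\operatorname{tr}e^{G_{\mathbf 1}}}.$$
By Section 3.2 and the induction hypothesis, $f^*\ll e^{(r+1+\ell)\varphi}$. Next, let $G(\theta)=G_{\mathbf 1}+\theta(G_\lambda-G_{\mathbf 1})$, which also comes from a system. Then
$$\ln R(z)=\int_0^1\frac{\operatorname{tr}\big((G_\lambda-G_{\mathbf 1})e^{G(\theta)}\big)}{\operatorname{tr}e^{G(\theta)}}\,d\theta.$$
The difference $G_\lambda-G_{\mathbf 1}$ involves only pairs that contain one of $v_0,\dots,v_{\ell-1}$. So it is a combination of two-site operators of norm at most $1$, with majorants of the coefficients adding up to at most $\ell(1+2z)$. The induction hypothesis for insertions of length $1$ gives
$$\ln R(z)-\ln R(0)\ll\ell\big((1+2z)e^\varphi-1\big).$$
By (3.2.1), we have $0<R(0)\le1$. Hence
$$R\ll\exp\big\{\ell\big((1+2z)e^\varphi-1\big)\big\}.$$
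Combining these bounds with (3.3.2) and (3.1.2), we obtain
$$f'\ll4r\,e^{(r+1)\varphi}\sum_{\ell\ge0}\Theta(z,\varphi)^\ell=r\varphi'e^{r\varphi}=(e^{r\varphi})'.\qquad∎$$

### (3.4) Proof of Theorem 1.6

Near $z=0$, the logarithmic derivative of $\operatorname{tr}e^{H+zW}$ is a finite linear combination of functions (3.1.1) with $r=1$. By Lemma 3.3, its Taylor series converges for $|z|<\delta^2/120$.

Thus $\operatorname{tr}e^{H+zW}$ agrees near $0$ with the exponential of a function holomorphic in that disc. Since $\operatorname{tr}e^{H+zW}$ is entire, the two agree on the whole disc. Hence there are no zeros in it. ∎

## 4. Approximation

### (4.1) Interpolation

We follow Section 2.2 of [Ba16]. Write $H=B+V$. In Theorem 1.2 we take $B=0$, and in Theorem 1.6 we take $B=\sum_ib_i$. In both cases $\|V\|\le n$, and $\operatorname{tr}e^B$ is a product of one-site traces. Let
$$p(z)=\frac{\operatorname{tr}e^{B+zV}}{\operatorname{tr}e^B}.$$
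By the Dyson series and Hölder's inequality, $|p(z)|\le e^{n|z|}$.

There are $\rho>1$ and a polynomial $\psi$, both depending only on $\delta$, such that
$$\psi(0)=0,\qquad\psi(1)=1,\qquad p(\psi(w))\ne0\quad\text{for}\quad|w|\le\rho.$$
In Theorem 1.2 we take $\psi(w)=w$ and $\rho=1/(1-\delta)$, since the condition of Theorem 1.1 is homogeneous in the coefficients. In Theorem 1.6 we apply Section 3 to the pairs $(B+tV,V)$ for $0\le t\le1$. This shows that $p\ne0$ at distance less than $\delta^2/120$ from $[0,1]$. Lemma 2.2.3 of [Ba16] provides a polynomial with $\psi(0)=0$ and $\psi(1)=1$ that maps a disc of radius greater than $1$ into any prescribed neighborhood of $[0,1]$.

The function $\ln p(\psi(w))$ vanishes at $0$, and its real part is $O(n)$ for $|w|\le\rho$. By Carathéodory's inequality, its $j$-th Taylor coefficient is $O(n\rho^{-j})$. So to find $\ln p(1)$ within $\epsilon$, it suffices to know the Taylor coefficients of $\ln p$ up to order
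$$N=O\big(\ln(2n/\epsilon)\big).$$

### (4.2) Computing the coefficients

If $B=0$, the coefficients of $p$ are $\tau(H^j)/j!$. We compute them by multiplying out the $|\mathcal E|^j$ products of strings. This proves Part 1 of Theorem 1.2.

For the remaining deterministic claims we sum over connected sets, as in [PR17] and [MH21]. For a set $\mathcal C$ of terms of $V$, define $p_{\mathcal C}$ by keeping only those terms, and let
$$L_{\mathcal C}=\sum_{\mathcal C'\subset\mathcal C}(-1)^{|\mathcal C\setminus\mathcal C'|}\ln p_{\mathcal C'}.$$
Then $\ln p=\sum_{\mathcal C}L_{\mathcal C}$ as power series.

Give each term its own variable. Then $L_{\mathcal C}$ consists of the monomials that involve exactly the terms of $\mathcal C$, so $L_{\mathcal C}=O(z^{|\mathcal C|})$. If $\mathcal C$ splits into two non-empty parts with disjoint supports, then each $p_{\mathcal C'}$ factors and $L_{\mathcal C}=0$. Hence only connected sets with $|\mathcal C|\le N$ matter.

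Such a set involves at most $kN$ sites, where $k=2$ in Theorem 1.6. Restrict $B$ to these sites, and form the block matrix with $N+1$ copies of $B$ on the diagonal and the sum of the terms of $\mathcal C$ just above it. Up to normalization, the coefficients of $p_{\mathcal C}$ are the traces of the blocks in the first row of its exponential. For fixed $k$ and bounded dimensions, this takes $e^{O(N)}$ operations, with polynomially many bits of precision.

In Theorem 1.6 there are $n^{O(N)}$ sets $\mathcal C$. If $k$ and the degree are fixed, there are only $ne^{O(N)}$ connected ones, and they can be listed in polynomial time [PR17]. This proves Part 2 of Theorem 1.2 and completes the proof of Theorem 1.6.

### (4.3) The randomized algorithm

We turn Lemma 2.3 into a random walk. From a state $\pi$, choose a move $\mu$ with density
$$|c_\pi(\mu)|\,\omega(\pi^\mu)/\omega(\pi)$$
and go to $\pi^\mu$. With the remaining probability, stop. To sample a step, draw from the explicit density on the right of (2.3.1) or (2.3.2), and accept with probability equal to the ratio of the two densities. A rejection stops the walk. After $j$ steps the profile has at most $j+1$ pieces, so a step takes time polynomial in $n$, $|\mathcal E|$ and $j$.

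Start at $\pi_0=(\mathbf 1,P)$, which has weight $1$. Let $\pi_j=(\lambda_j,S_j)$ for $0\le j<J$ be the states visited. Let $\zeta_j$ be the product of the phases $c/|c|$ of the first $j$ moves.

By (2.1.1), the walk stops at a state with $S\ne I$ with probability at least $\delta$. Two consecutive states cannot both have $S=I$. Hence $\mathbf E J^2=O(\delta^{-2})$. Iterating Lemma 2.3 and using that $T/\omega$ is bounded, we get
$$\frac{\tau(Pe^H)}{\tau(e^H)}=\mathbf E\sum_{j<J:\ S_j=I}\frac{\zeta_j}{\omega(\pi_j)}.$$
The sum on the right is at most $J$ in absolute value.

The same applies to $zH$ for $0\le z\le1$, and
$$\ln\tau(e^H)=\int_0^1\sum_Pa_P\,\frac{\tau(Pe^{zH})}{\tau(e^{zH})}\,dz,\qquad\sum_P|a_P|\le n.$$
Choose $z$ uniformly, choose $P$ with probability proportional to $|a_P|$, and run the walk. This gives an unbiased estimator of $\ln\tau(e^H)$ with second moment $O(n^2/\delta^2)$. By Chebyshev's inequality, the average of $O(n^2/(\delta\epsilon)^2)$ independent runs is within $\epsilon$ of $\ln\tau(e^H)$ with probability at least $3/4$. This proves Part 3 of Theorem 1.2. ∎

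## 5. Proof of Theorem 1.4

### (5.1) A hard problem

Consider CNF formulas in which each clause has three distinct variables and each variable occurs exactly five times. For some absolute $\gamma_0>0$, it is NP-hard to distinguish satisfiable formulas of this kind from those in which every assignment violates at least a fraction $\gamma_0$ of the clauses [Fe98, Proposition 2.1.2].

Replace the five occurrences of each variable by five new variables, and join these in a cycle of implications. This multiplies the number of clauses by $4$; call the new number $m$. Any two of the new clauses share at most one variable, and each variable occurs three times.

Satisfiability is preserved. An assignment violating $j$ new clauses gives an assignment violating at most $5j$ old ones. So in the second case every assignment violates at least $\gamma m$ new clauses, where $\gamma=\gamma_0/20$.

Let $\Gamma$ be the graph whose vertices are the occurrences of literals in the new formula. Two vertices are adjacent if they lie in the same clause or are complementary literals. The graph has at most $3m$ vertices and degree at most $4$, and any two clauses are joined by at most one edge.

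Fix Pauli strings $P_v$, one for each vertex, that anticommute exactly when the vertices are adjacent. For example, use one qubit for each edge.

**(5.2) Lemma.** *Suppose that every assignment violates at least $\gamma m$ clauses. Then for every unit vector $\xi$, the numbers $x_v=\langle\xi,P_v\xi\rangle$ satisfy*
$$\sum_vx_v^2\le(1-\gamma')m,\qquad\text{where}\quad\gamma'=\gamma/60.$$

*Proof.* For a clause $K$, let $|x_K|^2=\sum_{v\in K}x_v^2$. If $|x_K|>0$, put
$$A_K=\frac1{|x_K|}\sum_{v\in K}x_vP_v.$$
The strings of a clause anticommute, so $A_K^2=I$. Hence $|x_K|=\langle\xi,A_K\xi\rangle\le1$.

Call $K$ *tight* if $|x_K|\ge0.99$. Then $\|A_K\xi-\xi\|\le\sqrt{0.02}$. For two tight clauses,
$$\big\|[A_K,A_{K'}]\xi\big\|=\big\|[A_K-I,\,A_{K'}-I]\xi\big\|\le4\sqrt{0.02}<0.6.$$
In each tight clause, select a vertex with the largest $|x_v|$. Suppose that two selected vertices $v\in K$ and $w\in K'$ are complementary. Then $vw$ is the only edge between $K$ and $K'$, so
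$$[A_K,A_{K'}]=\frac{2x_vx_w}{|x_K||x_{K'}|}\,P_vP_w.$$
This is a unitary operator times a number of absolute value at least $2/3$, which is a contradiction.

So the selected literals are consistent, and one assignment satisfies all tight clauses. Hence at least $\gamma m$ clauses are not tight. Each of them has $|x_K|^2\le1-1/60$, and the lemma follows. ∎

### (5.3) The Hamiltonian

Let $k\ge5$, and put
$$a=\lfloor(k-1)/4\rfloor,\qquad b=\lfloor\Delta/2\rfloor,\qquad r=ab\ge k\Delta/24.$$
For each vertex $v$ of $\Gamma$ we introduce $r$ strings $P_{v,1},\dots,P_{v,r}$, split into $a$ groups of size $b$.

For each edge $vw$, each group of $v$ and each group of $w$, we introduce one qubit. The strings of the first group act on it as $\sigma^x$ and those of the second as $\sigma^z$. In addition, each string acts as $\sigma^z$ on a private qubit.

The supports have size at most $4a+1\le k$, and the degree is at most $2b\le\Delta$. The strings $P_{v,j}$ and $P_{w,j'}$ anticommute exactly when $v$ and $w$ are adjacent. Let
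$$H=\beta\sum_{v,j}P_{v,j}.$$

Because of the private qubits, a product of the strings $P_{v,j}$ has trace $0$ unless each string occurs an even number of times. In that case its normalized trace is a sign determined by the commutation relations. The operators $P_v\otimes\sigma^z_{v,j}$ have the same relations and the same property. Expanding the exponential, we conclude that
$$\tau(e^H)=\mathbf E\,\tau\Big(\exp\Big\{\beta\sum_vM_vP_v\Big\}\Big),\tag{5.3.1}$$
where the $M_v$ are independent sums of $r$ independent uniform signs, and $\tau$ is the normalized trace on the appropriate space.

### (5.4) Proof of Theorem 1.4

Suppose first that the formula is satisfiable. Choosing one true literal in each clause gives an independent set $\mathcal I$ of $m$ vertices of $\Gamma$. By Jensen's inequality, replacing $M_v$ by $\mathbf EM_v=0$ for $v\notin\mathcal I$ does not increase (5.3.1). The remaining strings commute, so
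$$\ln\tau(e^H)\ge rm\ln\cosh\beta\ge\frac{r\beta^2m}2\Big(1-\frac{\beta^2}6\Big).\tag{5.4.1}$$

Suppose now that every assignment violates at least $\gamma m$ clauses. Let $N=\lceil12/\gamma'\rceil$. Let $Y$ be the set of vectors $y=(y_v)$ whose coordinates are multiples of $1/N$ in $[-1,1]$ and which satisfy
$$\sum_vy_v^2\le(1-\gamma'/2)m.$$
The largest eigenvalue of $\sum_vM_vP_v$ equals $\sum_vM_vx_v$, for some vector $x$ as in Lemma 5.2. Round each $x_v$ to a multiple of $1/N$ in the direction of the sign of $M_v$. This does not decrease $\sum_vM_vx_v$, and it increases $\sum_vx_v^2$ by at most $6m/N\le\gamma'm/2$. So the rounded vector lies in $Y$, and by (5.3.1),
$$\tau(e^H)\le\sum_{y\in Y}\mathbf E\exp\Big\{\beta\sum_vM_vy_v\Big\}\le(2N+1)^{3m}\exp\Big\{\frac{r\beta^2m}2\Big(1-\frac{\gamma'}2\Big)\Big\}.\tag{5.4.2}$$

Let $C_0=6\big(2+3\ln(2N+1)\big)/\gamma'$, and choose a rational $\beta>0$ with
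$$C_0\le r\beta^2\le2C_0.$$
Then $\beta\le\sqrt{48C_0/(k\Delta)}$. If $k$ exceeds a suitable absolute constant $k_0$, we also have $\beta^2\le\gamma'$. In that case the lower bound (5.4.1) exceeds the logarithm of the upper bound (5.4.2) by at least
$$\frac{C_0\gamma'm}6-3m\ln(2N+1)=2m.$$
An approximation of $\operatorname{tr}e^H$ within a factor of $2$ therefore distinguishes the two cases. ∎

## References

[AS80] M. Aizenman and B. Simon, Local Ward identities and the decay of correlations in ferromagnets, *Comm. Math. Phys.* 77 (1980), 137–143.

[B+24] A. Bakshi, A. Liu, A. Moitra and E. Tang, High-temperature Gibbs states are unentangled and efficiently preparable, *Proceedings of FOCS*, 2024.

[Ba16] A. Barvinok, *Combinatorics and Complexity of Partition Functions*, Springer, 2016.

[Ba17] A. Barvinok, Computing the partition function of a polynomial on the Boolean cube, in *A Journey through Discrete Mathematics*, Springer, 2017, 135–164.

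[Ba26] A. Barvinok, On the dependence of the zero-free region of a partition function on the external field, preprint arXiv:2608.03687.

[BB21] A. Barvinok and N. Barvinok, More on zeros and approximation of the Ising partition function, *Forum Math. Sigma* 9 (2021).

[Fe98] U. Feige, A threshold of ln n for approximating set cover, *J. ACM* 45 (1998), 634–652.

[G+16] A. Galanis, D. Štefankovič and E. Vigoda, Inapproximability of the partition function for the antiferromagnetic Ising and hard-core models, *Combin. Probab. Comput.* 25 (2016), 500–559.

[H+20] A. Harrow, S. Mehraban and M. Soleimanifar, Classical algorithms, correlation decay, and complex zeros of partition functions of quantum many-body systems, *Proceedings of STOC*, 2020.

[Ki26] B. T. Kiani, Sharp universal death of entanglement threshold for Pauli Hamiltonians, preprint arXiv:2609.30149.

[K+14] M. Kliesch, C. Gogolin, M. Kastoryano, A. Riera and J. Eisert, Locality of temperature, *Phys. Rev. X* 4 (2014), 031019.

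[MH21] R. Mann and T. Helmuth, Efficient algorithms for approximating quantum partition functions, *J. Math. Phys.* 62 (2021), 022201.

[MM24] R. Mann and R. Minko, Algorithmic cluster expansions for quantum problems, *PRX Quantum* 5 (2024), 010305.

[PR17] V. Patel and G. Regts, Deterministic polynomial-time approximation algorithms for partition functions and graph polynomials, *SIAM J. Comput.* 46 (2017), 1893–1919.

[P+24] V. Patel, G. Regts and A. Stam, A near-optimal zero-free disk for the Ising model, *Combinatorial Theory* 4 (2024).

[P+26] H. Putterman, A. Zlokapa and J. Cotler, When quantum thermal states look classical, preprint, 2026.

[Ru69] D. Ruelle, *Statistical Mechanics: Rigorous Results*, Benjamin, 1969.

[SS14] A. Sly and N. Sun, Counting in two-spin models on d-regular graphs, *Ann. Probab.* 42 (2014), 2383–2416.

[X+24] Z.-P. Xu, R. Schwonnek and A. Winter, Bounding the joint numerical range of Pauli strings by graph parameters, *PRX Quantum* 5 (2024), 020318.

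[YZ26] Y. Yin and X. Zhang, Deterministic approximate counting beyond bounded degree, preprint arXiv:2611.41741.
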